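\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\co}{\mathcal O}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fq}{\mathfrak q}
\newcommand{\HH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\N}{\mathrm N}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
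\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Theorem}{Theorem}
\newtheorem{bigCor}[Theorem]{Corollary}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\numberwithin{equation}{section}

\begin{document}
\title{Anticyclotomic regulators of non-CM elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cyclotomic $p$-adic heights of Heegner points on an
elliptic curve $E$ in an anticyclotomic tower, for $p$ a prime of good
ordinary reduction. These heights are conjectured to be generically
nonzero. For curves with complex multiplication this was proved by Rubin
and by Burungale and Disegni, using transcendence theory. We prove the
conjecture without complex multiplication after a totally real base
change which depends only on $p$. For each $p>3$ there is one totally
real field over which, for suitable CM extensions, it holds on every
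branch of an anticyclotomic $\Z_p$-tower for every $p$-ordinary $E_{/\Q}$
with irreducible $p$-torsion. The proof shows that the leading $p$-adic
digit of the $\Lambda$-adic height is a product of two theta elements.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction and statement of results}

Let $F$ be a totally real field, and let $E_{/F}$ be a modular elliptic
curve of conductor $\fn$. Fix a prime $p>3$ such that $E$ has good
ordinary reduction at all primes above $p$. Let $K/F$ be a totally
imaginary quadratic extension whose relative discriminant $\fd$ is
nontrivial and prime to $p\fn$. Write $\fn=\fn^+\fn^-$, where the primes
dividing $\fn^+$ split in $K$ and those dividing $\fn^-$ are inert. We
impose the Heegner hypothesis: $\fn^-$ is squarefree, and the number of
its prime factors is congruent to $[F:\Q]-1$ modulo $2$.

Choose a prime $\fl\nmid\fn\fd$ of $F$, of residue characteristic $\ell$,
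and let $K_\infty=\bigcup K_n$ be the anticyclotomic tower of $\fl$-power
conductor over $K$. Its Galois group has the form
$$
G=\Delta\times\Gamma,\qquad \Delta\text{ finite},\quad
\Gamma\cong\Z_\ell^{[F_\fl:\Q_\ell]}.
$$
There are Heegner points $P_n\in E(K_n)$. For a character
$\chi:G\to\bar\Q_p^\times$ of conductor $\fl^n$, put
$$
P_\chi=\sum_{\sigma\in\Gal(K_n/K)}\chi(\sigma)^{-1}\sigma P_n,
\qquad h(\chi)=\langle P_\chi,P_{\chi^{-1}}\rangle,
$$
where $\langle\ ,\ \rangle$ is the canonical cyclotomic $p$-adic height
pairing. When $\fl\mid p$, the numbers $h(\chi)$ are interpolated, up to
explicit nonzero factors, by the $\Lambda$-adic height $\HH$ of the
Heegner points (see \S\ref{congruence section}). Each character $\chi_0$
of $\Delta$ determines a \emph{branch} $\HH^{\chi_0}$, which lies in the
fraction field of $\Z_p[\chi_0][[\Gamma]]$. By the $p$-adic Gross--Zagier
formulae of Howard \cite{howard} and Disegni \cite{disegni}, $\HH$ is
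essentially the linear term, in the cyclotomic variable, of the $p$-adic
$L$-function of $E_{/K}$.

Cornut and Vatsal \cite{cornut,vatsal,CV2} proved that the points
$P_\chi$ are generically nonzero. One expects the same of their heights.
This is a weak form of Schneider's nondegeneracy conjecture
\cite{schneider}; see Mazur--Rubin \cite{MR} for $F=\Q$ and
Burungale--Disegni \cite{BuDi} in general. For curves over $\Q$ with
complex multiplication by $K$, the nonvanishing of the anticyclotomic
regulator was proved by Rubin in the appendix to the paper of Agboola and
Howard \cite{AH}. It is what shows that their formula
$\mathcal X\cdot\mathcal R=(\mathcal L_1)$ is not an equality of zeros.
Burungale and Disegni extended this to CM abelian varieties. Both proofs
depend on a transcendence theorem of Bertrand \cite{bertrand} which
requires complex multiplication. At supersingular primes one can instead
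compare two splittings of the Hodge filtration, as Kobayashi does in
\cite{kobayashi}. For non-CM curves at ordinary primes the published
evidence we know of consists of computations for individual curves, such
as those of \cite{BCS}.

Call a prime $v\mid p$ of $F$ \emph{anomalous for $K$} if it is inert in
$K$ and $a_v(E)\equiv\pm1\pmod p$. The congruence says that the reduction
of $E$ has a point of order $p$ over the residue field of $K_v$. Our main
result is the following.

\begin{Theorem}\label{main}
Assume that
\begin{enumerate}
\item[(a)] $E[p]$ is an irreducible $\Gal(\bar F/F)$-module, and
$p\nmid\ord_w(j_E)$ for all $w\mid\fn^-$;
\item[(b)] among the primes above $p$ other than $\fl$, exactly one is
anomalous for $K$, and this prime $v$ is unramified over $\Q$.
\end{enumerate}
Then the following hold.
\begin{enumerate}
\item If $\fl\mid p$, then $\HH^{\chi_0}\ne0$ for every character
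$\chi_0$ of $\Delta$. More precisely, there is an integer $m\ge1$,
depending only on $E_{/K_v}$, such that $p^m\HH^{\chi_0}$ is a quotient
of two power series with $\mu$-invariant zero.
\item If $F_\fl=\Q_\ell$, whether or not $\ell=p$, then $h(\chi)\neq0$
for all but finitely many finite order characters $\chi$ of $G$.
\end{enumerate}
\end{Theorem}

Every ordinary curve becomes anomalous over a residue field extension of
degree $(p-1)/2$. Hypothesis (b) can therefore be arranged by a base
change which does not depend on the curve.

\begin{Theorem}\label{potential}
For every prime $p>3$ there are a totally real field $F$ and distinct
primes $\fl,v$ of $F$ above $p$, with $F_\fl=\Q_p$, having the following
property. Let $E_{/\Q}$ be any elliptic curve with good ordinary
reduction at $p$ and with $E[p]$ irreducible, and let $N$ be its
conductor. Let $K/F$ be any totally imaginary quadratic extension in
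which $v$ is inert and all other primes dividing $pN$ split. Then every
branch of the $\Lambda$-adic height $\HH$ of $E_{/K}$ is nonzero, and
$h(\chi)\ne0$ for all but finitely many $\chi$ of $\fl$-power conductor.
\end{Theorem}

Theorems of Nekov\'a\v r and Disegni then give the following consequence
for the $p$-adic Birch and Swinnerton-Dyer conjecture.

\begin{bigCor}\label{bsd}
In the situation of Theorem \ref{main}(2) or of Theorem \ref{potential},
suppose that $E$ does not have complex multiplication. For all but
finitely many $\chi$, the $\chi$-part of the Mordell--Weil group has rank
one and the cyclotomic $p$-adic $L$-function of $E_{/K}$ twisted by
$\chi$ has a simple zero at the central point. The kernel of the $p$-adic
height pairing on $E(K_n)\otimes\Q_p$ has bounded dimension as $n$
varies, while $E(K_n)$ has rank $[K_n:K]+O(1)$.
\end{bigCor}

The argument needs $v\ne\fl$, so we do not prove the conjecture in its
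original setting, where $F=\Q$ and $\fl=p$. Over $\Q$, Theorem
\ref{main}(2) does apply to the towers with $\ell\ne p$, provided that
$p$ is inert in $K$ and $a_p\equiv\pm1\pmod p$.

The proof rests on the fact, known since Mazur and Tate \cite{MT}, that
local heights at anomalous primes can have denominators. The prime $v$
splits completely in $K_\infty/K$, and we show that the denominators at
the places above it do not cancel. Modulo integers, the leading term of
the local height at $v$ is a quadratic form which factors as a product
$\lambda_0\lambda_1$ of linear forms on $E(K_v)/p$. It follows that
$p^m\HH$ is congruent modulo $p$ to a unit times a product
$\Theta(\lambda_0)\Theta(\lambda_1)$ of theta elements on a definite
quaternion algebra (Theorem \ref{congruence}). Each factor is linear in
the Heegner points, and so can be studied by equidistribution. The passage
from localizations of Heegner points to theta elements is due to Bertolini
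and Darmon \cite{BD}. Our treatment of theta elements follows Cornut and
Vatsal, and the geometric input is a version of a lemma of Ihara
\cite{ihara} in which the coefficient prime equals the residue
characteristic.

The paper is arranged as follows. In the first section we compute the
local heights modulo integers. In the second we show that CM points
generate $E(K_v)/p$, and deduce that no nonzero linear form on this space
has vanishing theta element. The third section contains the congruence for
$\HH$ and the proofs of the results above.

\subsection{Notation and conventions}
Hypotheses (a) and (b) are in force until \S\ref{applications}. A hat on a
field, algebra or order denotes its finite ad\`eles or profinite
completion, and a superscript $v$ or $\fl$ means that the component at
that place is omitted. Put $\co_n=\co_{F,\fl}+\fl^n\co_{K,\fl}$. The field
$K_\infty$ is defined by the reciprocity isomorphism
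$$
G\cong\hat K^\times/K^\times\hat F^\times(\hat\co_K^{\,\fl})^\times,
$$
and $K_n$ is the fixed field of $\co_n^\times$. Write $G_n=\Gal(K_n/K)$. A
character has conductor $\fl^n$ if it factors through $G_n$ and $n$ is
minimal. The group $\Gal(K/F)$ acts on $G$ by inversion, and we write
$\iota$ for the corresponding involution of group rings.

We fix the splitting $G=\Delta\times\Gamma$. For all large $n$ we have
$G_n=\Delta\times\Gamma_n$ with $\Gamma_n$ a quotient of $\Gamma$, and
$\Gal(K_{n+1}/K_n)\cong\co_n^\times/\co_{n+1}^\times$. Only such $n$ will
be considered.

Fix an embedding $\bar F\hookrightarrow\bar F_v$. Since
$K_v^\times=F_v^\times\co_{K,v}^\times$, the prime $v$ splits completely
in $K_\infty/K$, and the embedding gives a map
$\loc:E(K_\infty)\to E(K_v)$. Let $k$ and $k'$ be the residue fields of
$F_v$ and $K_v$, let $q=\#k$, and let $\Fr$ generate $\Gal(K_v/F_v)$. For
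a place $w\mid p$, let $\alpha_w\in\Z_p^\times$ be the unit root of
Frobenius. It gives the action of Frobenius on the $p$-power torsion
points of the reduced curve. Define $\epsilon=\pm1$ by
$\alpha_v\equiv\epsilon\pmod p$.


\section{Local heights}


\subsection{The Mazur--Tate pairing}

Let $L/F$ be a finite extension. Applying $p^{-1}\log_p$ to the
cyclotomic character gives an id\`ele class character
$$
\rho=\sum_w\rho_w:\mathbf A_L^\times/L^\times\longrightarrow\Z_p.
$$
Let $\cP$ be the Poincar\'e biextension of $E\times E$ by $\mathbf G_m$.
For a finite place $w$, a \emph{$\rho_w$-splitting} is a function
$\psi_w:\cP(L_w)\to\Q_p$ which is additive for both partial group laws and
satisfies $\psi_w(ce)=\rho_w(c)+\psi_w(e)$ for $c\in L_w^\times$. Write
$\cE$ for the N\'eron model of $E$ at $w$ and $\hat E$ for its formal
group. Mazur and Tate \cite[\S1]{MT} construct canonical splittings,
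characterized as follows.
\begin{enumerate}
\item[(i)] If $w\nmid p$, then $\cP$ extends to a biextension of
$\cE^0\times\cE$, and $\psi_w$ is the unique splitting which vanishes on
its integral points.
\item[(ii)] If $w\mid p$, then the formal completion of $\cP$ has a unique
trivialization $s$ as a biextension of $\hat E\times\hat E$, and $\psi_w$
is the unique splitting which vanishes on $s(P,Q)$ for all $P,Q$ in the
kernel of reduction.
\end{enumerate}
The height of $P,Q\in E(L)$ is
$\langle P,Q\rangle_L=\sum_w\psi_w(e)$, for any $e\in\cP(L)$ above
$(P,Q)$. It is symmetric and Galois invariant, and
$\langle P,Q\rangle_{L'}=\langle P,\Tr_{L'/L}Q\rangle_L$ for $P\in E(L)$
and $Q\in E(L')$.

Since $\rho_w$ takes values in $\Z_p$, the class of $\psi_w(e)$ modulo
$\Z_p$ depends only on $(P,Q)$. This defines a bilinear pairing
$$
b_w:E(L_w)\times E(L_w)\longrightarrow\Q_p/\Z_p.
$$
By the uniqueness of the canonical splittings, $b_w$ is symmetric and is
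compatible with automorphisms of $L$ over $F$. Extending all pairings
$\Z_p$-linearly to $E(L)\otimes\Z_p$, we have
\begin{equation}\label{sum}
\langle P,Q\rangle_L\equiv\sum_w b_w(P,Q)\pmod{\Z_p}.
\end{equation}

\begin{Lem}\label{integral}
Let $A_w$ be the geometric component group of $\cE$ if $w\nmid p$, and the
group of points of the reduction of $E$ over the residue field of $w$ if
$w\mid p$. If $P,Q\in E(L)\otimes\Z_p$ both have trivial image in
$A_w\otimes\Z_p$, then $b_w(P,Q)=0$.
\end{Lem}
\begin{proof}
By (i) and (ii), $b_w$ vanishes on pairs of points in the kernel of
$E(L_w)\to A_w$. The lemma follows because $\Z_p$ is flat over $\Z$.
\end{proof}


\subsection{The anomalous prime}\label{anomalous section}

Write $b$ for the pairing $b_v$ on $E(K_v)$, write $\co$ for the ring of
integers of $K_v$, and let $\tilde E$ be the reduction of $E$ at $v$. The
field $K_v$ is unramified over $\Q_p$, so
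\begin{equation}\label{trace}
\rho_v(1+pz)\equiv\pm\Tr_{k'/\F_p}(z)\pmod p\qquad(z\in\co),
\end{equation}
the sign depending on the normalization of class field theory.

\begin{Prop}\label{denominator}
The pairing $b$ is not identically zero.
\end{Prop}
\begin{proof}
Choose $P\in E(K_v)$ whose reduction has order $p$. The restriction
$\cP_P$ of $\cP$ to $\{P\}\times\cE$ is a $\mathbf G_m$-torsor on $\cE$.
Choose a section $e$ of it on a Zariski neighbourhood of the origin of the
special fibre, and let $t$ be a parameter on $\hat E$. The $p$-th power of
$e$ for the first group law is a section of $\cP_{pP}$. As $pP$ lies in
the kernel of reduction, we may write
$$
e(t)^p=g(t)\,s(pP,t),\qquad g\in\co[[t]]^\times.
$$
Thus $p\,\psi_v(e(t))=\rho_v(g(t))$ for all $t\in p\co$.

Modulo $p$, the section $s(pP,t)$ becomes $s(0,t)$, which is the
tautological trivialization of $\cP_0$. Hence the reduction $\bar g$ is
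the expansion at the origin of a rational function on $\tilde E$ with
divisor $pD$, where $D$ is the divisor of the reduction of $e$. The
divisor $D$ is not principal, since the reduction of $P$ is nonzero. So
$\bar g$ is not a $p$-th power, and $d\bar g/\bar g$ is a nonzero
differential. It is regular because the divisor of $\bar g$ is divisible
by $p$, and therefore it vanishes nowhere on $\tilde E$. This shows that
$g(t)=g(0)(1+ct+\cdots)$ with $c\in\co^\times$.

Let $Q_z$ be the point with parameter $pz$. By (\ref{trace}),
$$
b(P,Q_z)=b(P,Q_z)-b(P,0)=\pm\frac1p\Tr_{k'/\F_p}(cz),
$$
and this is nonzero for a suitable $z\in\co$.
\end{proof}

The pairing $b$ vanishes on pairs of points in the kernel of reduction,
which has finite index. Its values therefore generate $p^{-m}\Z_p/\Z_p$
for some integer $m$, and $m\geq1$ by the proposition. This is the integer
of Theorem \ref{main}. Set $M=E(K_v)/pE(K_v)$. Reducing $p^mb$ modulo $p$
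gives a nonzero, $\Fr$-invariant, symmetric bilinear form
$$
\beta:M\times M\longrightarrow\F_p.
$$
As $\tilde E$ is ordinary, $\tilde E(k')/p$ has order $p$. Let
$$
\lambda_0:M\longrightarrow\tilde E(k')/p\cong\F_p
$$
be the reduction map.

\begin{Cor}\label{factorization}
There is a nonzero linear form $\lambda_1$ on $M$ such that
$$
2\beta(P,Q)=\lambda_0(P)\lambda_1(Q)+\lambda_1(P)\lambda_0(Q).
$$
Moreover $\lambda_i\circ\Fr=\epsilon\lambda_i$ for $i=0,1$.
\end{Cor}
\begin{proof}
The kernel of $\lambda_0$ is the image in $M$ of the kernel of reduction,
so $\beta$ is identically zero on it. Hence the nonzero quadratic form
$\beta(P,P)$ is divisible, as a polynomial, by $\lambda_0$. Let
$\lambda_1$ be the quotient. Frobenius acts on $\tilde E(k')/p$ by
$\alpha_v\equiv\epsilon$, so $\lambda_0\circ\Fr=\epsilon\lambda_0$. The
invariance of $\lambda_0\lambda_1$ then gives the same relation for
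$\lambda_1$.
\end{proof}


\section{Heegner points and theta elements}


\subsection{The modular parametrization}

Fix a real place of $F$, and let $B$ be the quaternion algebra ramified
exactly at the other real places and at the primes dividing $\fn^-$. Fix
an embedding $K\hookrightarrow B$ and an Eichler order $R\supset\co_K$ of
level $\fn^+$. Let $U\subset\hat R^\times$ be the principal congruence
subgroup whose level is a high power of an auxiliary prime not dividing
$p\fl\fn\fd$. Let $X_{/F}$ be the Shimura curve with
$$
X(\C)=B^\times\backslash(\C-\mathbf R)\times\hat B^\times/U,
$$
completed at the cusps if $B=M_2(\Q)$. The reduced norm identifies its set
of geometric components with $F_+^\times\backslash\hat F^\times/\nr(U)$.
Let $J_{/F}$ be the product of the Jacobians of these components.

\begin{Lem}\label{parametrization}
There is a morphism $\phi:X\to E$ over $F$ with the following properties.
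\begin{enumerate}
\item It is invariant under the right action of
$\hat F^\times\hat R^\times$, and each Atkin--Lehner involution at a prime
dividing $\fn$ multiplies it by a sign.
\item $T_\fl\phi=a_\fl(E)\phi$.
\item The induced map $J[p]\to E[p]$ is surjective.
\end{enumerate}
\end{Lem}
\begin{proof}
The space $\Hom_F(J,E)\otimes\Q$ is a rational structure on the
$U$-invariants of the Jacquet--Langlands transfer to $B$ of the
automorphic representation of $E$; see \cite[\S3.2]{YZZ}. Its
$\hat R^\times$-invariants form a line. Let $\phi_0$ generate the
intersection of this line with $\Hom_F(J,E)$. Then $\phi_0$ has the
equivariance properties in (1) and (2). It is not divisible by $p$, so it
is nonzero on $J[p]$. By (a) it maps $J[p]$ onto $E[p]$.

Let $F_U/F$ be the abelian extension over which the components of $X$ are
defined. It is unramified at $v$. There are infinitely many primes $\fq$
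split in $F_U$ with $a_\fq(E)\not\equiv\N\fq+1\pmod p$. Indeed, the
restriction of $E[p]$ to $\Gal(\bar F/F_U)$ is semisimple, and otherwise
it would contain the trivial character. By (a) it would then be trivial,
which is impossible as $\mu_p\not\subset F_U$.

Choose such a $\fq$, prime to $\fl$ and to the level of $U$. For $x\in X$
the divisor $T_\fq x-(\N\fq+1)x$ has degree zero on each component, and we
let $\phi(x)$ be its image under $\phi_0$. The map which $\phi$ induces on
$J$ is $(a_\fq(E)-\N\fq-1)\phi_0$, and (1)--(3) follow.
\end{proof}

Let $z_0\in\C-\mathbf R$ be a fixed point of $K^\times$. With a suitable
normalization of the reciprocity map, an id\`ele $t\in\hat K^\times$ acts
on CM points by $[z_0,g]\mapsto[z_0,tg]$. Identify $B_\fl$ with
$\End_{F_\fl}(K_\fl)$ so that $R_\fl=\End(\co_0)$. Choose an
$\co_{F,\fl}$-basis $(\vartheta,1)$ of $\co_0$ and a uniformizer $\varpi$
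of $F_\fl$, and set
$$
g_n=\begin{pmatrix}\varpi^n&0\\0&1\end{pmatrix}\in B_\fl^\times,
\qquad P_n=\phi([z_0,g_n])\in E(K_n).
$$
Note that $g_n\co_0=\co_n$. The sublattices of $\co_n$ of index $\N\fl$
are $\varpi\co_{n-1}$ and the lattices $t\co_{n+1}$ with
$t\in\co_n^\times/\co_{n+1}^\times$. Therefore
$$
\Tr_{K_{n+1}/K_n}P_{n+1}=a_\fl(E)P_n-P_{n-1}.
$$
Define $\kappa_n\in E(K_n)\otimes\Z_p$ by
$$
\kappa_n=\begin{cases}
\alpha_\fl^{-n}(P_n-\alpha_\fl^{-1}P_{n-1})&\text{if }\fl\mid p,\\
P_n&\text{if }\fl\nmid p.\end{cases}
$$
In the first case the $\kappa_n$ are compatible under the trace maps.

Let $\tau$ generate the decomposition group in $\Gal(K_\infty/F)$ of the
chosen place above $v$, so that $\loc\circ\tau=\Fr\circ\loc$.

\begin{Lem}\label{conjugation}
There are $\sigma_0\in G$ and a sign, both independent of $n$, such that
$\tau\kappa_n=\pm\sigma_0\kappa_n$.
\end{Lem}
\begin{proof}
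This is the usual computation. As $\tau$ and complex conjugation differ by
an element of $G$, it suffices to treat the latter. Choose $j\in B^\times$
with $jt=\bar tj$ for $t\in K$. Complex conjugation takes $[z_0,g_n]$ to
$[\bar z_0,g_n]=[z_0,jg_n]$.

At a prime $w\nmid\fn$, identify $R_w$ with $\End(\co_{K,w})$. Then $j$
is the product of an element of $K_w^\times$ and the conjugation map of
$K_w$, and the latter preserves $\co_{K,w}$ and, if $w=\fl$, every
$\co_n$. At a prime $w\mid\fn$, the element $j$ is the product of an
element of $K_w^\times$ and an element normalizing $R_w$. Thus
$jg_n\in t_0g_nW\hat R^\times$, where $t_0\in\hat K^\times$ and the product
$W$ of Atkin--Lehner elements do not depend on $n$. Now apply Lemma
\ref{parametrization}(1).
\end{proof}


\subsection{Supersingular reduction}

Let $\breve\co$ be the completion of the maximal unramified extension of
$\co_{F,v}$, and let $B'$ be the totally definite quaternion algebra over
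$F$ of discriminant $v\fn^-$. We use the following facts. For the first
two see \cite[\S\S9--11]{carayol}, \cite[\S10]{jarvis},
\cite[\S3]{CV1} and \cite[\S5]{zhang}, or \cite{DR} and \cite{buzzard}
when $F=\Q$. The third is \cite[Proposition 3.3]{gross}.

\begin{enumerate}
\item[(S1)] The curve $X$ has a smooth proper model $\cX$ over
$\co_{F,v}$, with special fibre $\bar\cX$. The curve $X_0$ obtained by
adding $\Gamma_0(v)$-level structure has a proper semistable model
$\cX_0$. The degeneracy maps $\pi_1,\pi_2:\cX_0\to\cX$ have degree $q+1$
and are bijective on geometric connected components. The special fibre of
$\cX_0$ is the union of the images of two closed immersions $i_1,i_2$ of
$\bar\cX$, which cross at the supersingular points. Up to the action of
$\hat F^\times$, the maps $\pi_1i_1$ and $\pi_2i_2$ are the identity, and
$\pi_2i_1$ and $\pi_1i_2$ are the $q$-power Frobenius.

\item[(S2)] There are an embedding $K\hookrightarrow B'$ and an
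isomorphism $\hat B^v\cong\hat B'^v$ compatible with the embeddings of
$K$, such that the completion of $\cX_{\breve\co}$ along the supersingular
points is
$$
B'^\times\backslash\cM\times(\hat B'^v)^\times/U^v.
$$
Here $\cM$ is the Lubin--Tate space of height two, a disjoint union of
formal discs which $B_v'^\times$ permutes transitively. Each disc maps
isomorphically to the formal neighbourhood of a supersingular point. For
$g\in(\hat B^v)^\times$, the CM point $[z_0,g]$ is $[m_0,g]$, where
$m_0\in\cM(\breve\co)$ is the canonical lifting attached to $K_v$.

\item[(S3)] If $\co_D$ is the maximal order of $B'_v$, the stabilizer in
$\co_D^\times$ of $m_0$ modulo $p^r$ is
$(\co_{K,v}+p^{r-1}\co_D)^\times$.
\end{enumerate}

The morphism $\phi$ extends to $\cX\to\cE$. Write $\bar\phi$ for its
special fibre and $\omega$ for a N\'eron differential. Define
$$
\Phi:B'^\times\backslash\hat B'^\times\longrightarrow\cE(\breve\co),
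\qquad\Phi(g)=\phi([g_vm_0,g^v]).
$$

\begin{Lem}\label{Phi}
The function $\Phi$ is continuous, takes values in $E(K_v)$, and is right
invariant under $\hat F^\times K_v^\times(\hat R^v)^\times$. If
$t\in\hat K^\times$ has image $\sigma\in G$, then
$\loc(\sigma P_n)=\Phi(tg_n)$.
\end{Lem}
\begin{proof}
Continuity and invariance under $\co_{K,v}^\times$ follow from (S3). By
weak approximation, $B'^\times(\hat B'^v)^\times$ is dense in
$\hat B'^\times$. For $g\in(\hat B'^v)^\times$ we have
$\Phi(g)=\phi([z_0,g])$. This point is fixed by the image of $K_v^\times$
under the reciprocity map, and so lies in $E(K_v)$. It is also unchanged
when $g$ is multiplied on the right by
$(\hat F^v)^\times(\hat R^v)^\times$. Both properties extend to all $g$ by
continuity. Invariance under $F_v^\times$ follows, since
$F^\times(\hat F^v)^\times$ is dense in $\hat F^\times$. In the last
formula we may now assume $t_v=1$, and it is then (S2).
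\end{proof}

\begin{Lem}\label{etale}
The map $\bar\phi$ is \'etale at some supersingular point. In particular
$\bar\phi^*\omega\ne0$.
\end{Lem}
\begin{proof}
Since $v$ is unramified over $p$, Lemma \ref{parametrization}(3) and
Raynaud's theorem \cite[Corollaire 3.3.6]{raynaud} show that
$J[p]\to E[p]$ extends to a faithfully flat map of finite flat group
schemes. Over $\bar k$, its multiplicative part is a surjection
$\mu_p^r\to\mu_p$, which is nonzero on Lie algebras. Hence
$\bar\phi^*\omega$ is nonzero on some geometric component of $\bar\cX$.

Let $g$ be the common genus of the components, and let $h\ge1$ be the
number of supersingular points on this one. By (S1), a component of $X_0$
has genus $2g+h-1$. The Riemann--Hurwitz formula gives
$$
2(2g+h-1)-2\ge(q+1)(2g-2),
$$
that is, $h\ge(q-1)(g-1)$. As $q>3$, we get $h>2g-2$. So
$\bar\phi^*\omega$ cannot vanish at all $h$ points.
\end{proof}

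Let $\hat B'^1$ be the kernel of the reduced norm on $\hat B'^\times$.

\begin{Thm}\label{generation}
For every nonzero linear form $\lambda:M\to\F_p$, the function
$\lambda\circ\Phi$ is not right invariant under $\hat B'^1$.
\end{Thm}
\begin{proof}
Suppose first that $\lambda$ is not a multiple of $\lambda_0$. It then
induces a nonzero map on $\hat E(p\co)/\hat E(p^2\co)$, a group of order
$q^2$. Choose $g$ so that $\bar\phi$ is \'etale at the reduction of
$[g_vm_0,g^v]$. The subgroup $(\co_{K,v}+p\co_D)^\times$ has index $q^2$
in $\co_D^\times$. Its cosets have representatives $\gamma$ of reduced
norm one, because the norm from $\co_{K,v}^\times$ to
$\co_{F,v}^\times$ is surjective. By (S2) and (S3), the $q^2$ points
$\Phi(g\gamma)\in E(K_v)$ are congruent modulo $p$ and pairwise
incongruent modulo $p^2$. Their differences from $\Phi(g)$ therefore
represent every class of $\hat E(p\co)/\hat E(p^2\co)$, and so $\lambda$
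is not constant on them.

Now suppose that $\lambda_0\circ\Phi$ is invariant under $\hat B'^1$. By
weak approximation, every supersingular point is the reduction of some
$[z_0,g]$ with $g_v=1$. If $[z_0,g]$ and $[z_0,g']$ lie on the same
component, then $\nr(g')\in F_+^\times\nr(g)\nr(U)$. Since
$\nr(B'^\times)=F_+^\times$, this gives
$g'\in B'^\times g\hat B'^1\co_{K,v}^\times U^v$. Consequently
$\lambda_0\circ\bar\phi$ is constant on the supersingular points of each
geometric component of $\bar\cX$. We derive a contradiction by adapting
the argument of Ihara \cite{ihara}.

Consider the morphism $\xi=\phi\pi_1-\epsilon\phi\pi_2:\cX_0\to\cE$, and
let $\pi$ be the $q$-power Frobenius of $\tilde E$. By (S1),
$$
\xi i_1=(1-\epsilon\pi)\bar\phi,\qquad
\xi i_2=-\epsilon(1-\epsilon\pi)\bar\phi.
$$
The isogeny $1-\epsilon\pi$ is separable, and its degree is divisible by
$p$. Over $\bar k$ we may therefore factor it as $V\circ\nu$, where
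$V:\tilde E'\to\tilde E$ is an \'etale isogeny of degree $p$. The maps
$\nu\bar\phi$ and $-\epsilon\nu\bar\phi$ lift $\xi$ through $V$ on the
two copies of $\bar\cX$.

At a crossing point $i_1(x)=i_2(x')$ we have
$\bar\phi(x')=\pi\bar\phi(x)$, so the two lifts differ there by
$\nu(1+\epsilon\pi)\bar\phi(x)$. Since $V\nu(1+\epsilon\pi)=1-\pi^2$, the
homomorphism $\nu(1+\epsilon\pi)$ sends $\tilde E(k')$ into $\ker V$. Its
restriction to $\tilde E(k')$ thus factors through $\lambda_0$. By our
assumption, the difference of the two lifts is the same element of
$\ker V$ at all crossing points on a given connected component. After
translating the second lift by this element, the two lifts glue.

The isogeny $V$ lifts to an \'etale isogeny $\cE'\to\cE$ over
$\breve\co$. As $\cX_0$ is proper, a section of a finite \'etale cover
over the special fibre extends to $\cX_{0,\breve\co}$. Hence $\xi$
factors through $\cE'$. Let $J_0$ be the product of the Jacobians of the
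components of $X_0$, and let $\xi_*:J_0\to E$ be the induced map. We have
shown that $\xi_*(J_0[p])$ is contained in the image of $\cE'[p]$, which
has order $p$. But $\xi_*$ is defined over $F$, so (a) forces
$\xi_*(J_0[p])=0$. Thus $\xi_*$ is divisible by $p$.

By the N\'eron mapping property, $\xi^*\omega$ is then divisible by $p$ on
the smooth locus of $\cX_0$. On the other hand,
$i_1^*\xi^*\omega=\bar\phi^*\omega$. This contradicts Lemma \ref{etale}.
\end{proof}


\subsection{Nonvanishing of theta elements}

For a linear form $\lambda:M\to\F_p$, define
$$
\Theta_n(\lambda)=\sum_{\sigma\in G_n}
\lambda(\loc\,\sigma\kappa_n)\,\sigma^{-1}\in\F_p[G_n].
$$
If $\fl\mid p$, these elements have a limit
$\Theta_\infty(\lambda)\in\F_p[[G]]$.

\begin{Lem}\label{functional equation}
There is an element $u\in\pm G$ such that
$\Theta_n(\lambda_i)^\iota=u\,\Theta_n(\lambda_i)$ for $i=0,1$ and all $n$.
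\end{Lem}
\begin{proof}
By Corollary \ref{factorization} and Lemma \ref{conjugation},
$$
\epsilon\lambda_i(\loc\,\sigma\kappa_n)
=\lambda_i(\loc\,\tau\sigma\kappa_n)
=\pm\lambda_i(\loc\,\sigma^{-1}\sigma_0\kappa_n).
$$
Multiplying by $\sigma^{-1}$ and summing over $G_n$ gives
$\epsilon\Theta_n(\lambda_i)=\pm\sigma_0^{-1}\Theta_n(\lambda_i)^\iota$.
\end{proof}

For each prime $\fq\mid\fd$, choose a uniformizer $\varpi_\fq$ of $K_\fq$.
Let $\Delta_1\subset\Delta$ be the subgroup generated by the images of
these elements.

\begin{Lem}\label{genus}
The images of the $\varpi_\fq$ form a basis of $\Delta_1$ over $\F_2$. If
$t\in\hat K^\times$ satisfies $t_\fl\in K^\times F_\fl^\times$ and has
finite order in $G$, then its image lies in $\Delta_1$. If $w\nmid\fl$ is
a prime of $K$ which is split over $F$, then its Frobenius in $G$ has
infinite order.
\end{Lem}
\begin{proof}
We have $K^\times\cap F_\fl^\times=F^\times$. So an id\`ele with trivial
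component at $\fl$ has trivial image in $G$ if and only if its ideal comes
from $F$. This proves the first and third claims. For the second we may
assume that $t_\fl=1$. A power of the ideal of $t$ comes from $F$, so this
ideal is stable under conjugation. It is therefore a product of ramified
primes and an ideal of $F$.
\end{proof}

The next result is a consequence of Ratner's theorem on unipotent flows.
It is the case of a totally definite algebra in
\cite[Theorem 2.9 and Corollary 2.10]{CV1}.

\begin{Thm}[Cornut--Vatsal]\label{CV}
Let $H\subset\hat B'^\times$ be a compact open subgroup. Let
$T\subset\hat K^\times$ be a finite set whose images in
$\Gal(K^{\mathrm{ab}}/K)$ are pairwise distinct modulo the image of
$\{t:t_\fl\in K^\times F_\fl^\times\}$. Then for all sufficiently large
$n$, the set
$$
\{(\delta tg_n)_{\delta\in T}:t\in\hat K^\times\}\subset
(B'^\times\backslash\hat B'^\times/H)^T
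$$
is a union of fibres of the reduced norm map to
$(F_+^\times\backslash\hat F^\times/\nr(H))^T$.
\end{Thm}

Let $\cA$ be the space of locally constant $\bar\F_p$-valued functions on
the compact space $B'^\times\backslash\hat B'^\times/\hat F^\times$, with
$\hat B'^\times$ acting by right translation. Let $\cA_0$ be the subspace
fixed by $\hat B'^1$.

\begin{Lem}\label{no invariants}
Let $w\nmid v\fn$ be a prime of $F$, and identify $R_w$ with
$M_2(\co_{F,w})$. If $\bar f\in\cA/\cA_0$ is nonzero and is fixed by
$\SL_2(\co_{F,w})$, then it is fixed by no other element of $\SL_2(F_w)$.
In particular, $\bar f+c\gamma\bar f\ne0$ whenever $c\in\bar\F_p^\times$
and $\gamma\in\GL_2(F_w)$ has determinant of odd valuation.
\end{Lem}
\begin{proof}
The subgroup $\SL_2(\co_{F,w})$ is maximal in $\SL_2(F_w)$, so it suffices
to show that $\bar f$ is not fixed by all of $\SL_2(F_w)$. Suppose that it
is, and lift it to $f\in\cA$. Then $h\mapsto hf-f$ is a homomorphism from
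the perfect group $\SL_2(F_w)$ to $\cA_0$, and hence is zero. By strong
approximation $f\in\cA_0$, a contradiction. For the last claim, note that
$\gamma\bar f$ is fixed by a conjugate of $\SL_2(\co_{F,w})$ which is not
contained in $\SL_2(\co_{F,w})$.
\end{proof}

\begin{Prop}\label{sums}
Let $f\in\cA-\cA_0$ be invariant under $R_\fq^\times$ for every
$\fq\mid\fd$, and let $\eta:\Delta\to\bar\F_p^\times$ be a character.
Suppose that, for all large $n$, the value $f(tg_n)$ depends only on the
image of $t\in\hat K^\times$ in $G$. Then for every sufficiently large $n$
there is a $t$ such that
$$
\sum_{\delta\in\Delta}\eta(\delta)^{-1}f(\delta tg_n)\ne0.
$$
\end{Prop}
\begin{proof}
Put $f^\sharp=\prod_{\fq\mid\fd}(1+\eta(\varpi_\fq)^{-1}\varpi_\fq)f$.
Applying Lemma \ref{no invariants} at each $\fq$ in turn shows that
$f^\sharp\notin\cA_0$. Choose a compact open subgroup $H$ which fixes
$f^\sharp$ and contains
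$R_\fq^\times\cap\varpi_\fq R_\fq^\times\varpi_\fq^{-1}$ for each
$\fq\mid\fd$. Let $T$ be a set of id\`eles which represents
$\Delta/\Delta_1$ and contains $1$. By Lemma \ref{genus}, the set $T$
satisfies the hypothesis of Theorem \ref{CV}, and the sum in the statement
equals
$$
\sum_{\delta\in T}\eta(\delta)^{-1}f^\sharp(\delta tg_n).
$$

Let $n$ be large, and suppose that this sum is zero for all $t$. Take any
$t$ and any $h\in\hat B'^1$. By Theorem \ref{CV}, the tuple obtained from
$(\delta tg_n)_\delta$ by replacing the entry $tg_n$ with $tg_nh$ is of
the form $(\delta t'g_n)_\delta$. Subtracting the sums for $t$ and $t'$
gives $f^\sharp(tg_nh)=f^\sharp(tg_n)$.

The subgroup $F_+^\times\nr(\hat K^\times)$ has index two in
$\hat F^\times$. It does not contain $\nr(H)$, because $\fd\ne(1)$ and
$\nr(H)\supset\co_{F,\fq}^\times$ for $\fq\mid\fd$. Hence
$\hat B'^\times=B'^\times\hat K^\times g_n\hat B'^1H$. It follows that
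$f^\sharp\in\cA_0$, which is a contradiction.
\end{proof}

\begin{Thm}\label{theta}
Let $\lambda:M\to\F_p$ be a nonzero linear form.
\begin{enumerate}
\item Suppose $\fl\mid p$. For every character
$\eta:\Delta\to\bar\F_p^\times$, the image of $\Theta_\infty(\lambda)$
under the induced map $\F_p[[G]]\to\bar\F_p[[\Gamma]]$ is nonzero.
\item Suppose $F_\fl=\Q_\ell$ with $\ell\ne p$. If $n$ is sufficiently
large, then $\eta(\Theta_n(\lambda))\ne0$ for every character
$\eta:G_n\to\bar\F_p^\times$ which is injective on $\Gamma_n$.
\end{enumerate}
\end{Thm}
\begin{proof}
Put $f=\lambda\circ\Phi$. By Lemma \ref{Phi} and Theorem \ref{generation},
$f$ lies in $\cA-\cA_0$ and is invariant under $(\hat R^v)^\times$.

In case (1), let $f^*=f-\alpha_\fl^{-1}g_1^{-1}f$. Then
$f^*\notin\cA_0$ by Lemma \ref{no invariants}. If $t$ has image $\sigma$
in $G$, we have
$\lambda(\loc\,\sigma\kappa_n)=\alpha_\fl^{-n}f^*(tg_n)$. Up to nonzero
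factors, the coefficients of the image of $\Theta_n(\lambda)$ in
$\bar\F_p[\Gamma_n]$ are therefore the sums of Proposition \ref{sums} for
$f^*$. For large $n$ they are not all zero.

In case (2) we take a trace, as in \cite{vatsal}. Let $\F$ be a finite
extension of $\F_p$ containing $\mu_{2\ell}$ and the values of all
$\bar\F_p$-valued characters of $\Delta$. Let $\ell^r$ be the number of
$\ell$-power roots of unity in $\F$. The degree $[\F(\eta):\F]$ is a power
of $\ell$, and an $\ell$-power root of unity in $\F(\eta)$ which does not
lie in $\F$ has trace zero. Let $n$ be large, and let
$Z=\Gal(K_n/K_{n-r})$ be the subgroup of order $\ell^r$ of the cyclic
group $\Gamma_n$. Suppose that $\eta(\Theta_n(\lambda))=0$. Multiplying by
$\eta(\sigma)$ and taking the trace to $\F$, we obtain
\begin{equation}\label{short sum}
\sum_{\delta\in\Delta}\sum_{z\in Z}\eta(\delta z)^{-1}
\lambda(\loc\,\delta z\sigma P_n)=0\qquad\text{for all }\sigma\in G_n.
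\end{equation}

For $n\geq2r$, the map $a\mapsto z_a=1+a\ell^{n-r}\vartheta$ induces an
isomorphism $\Z/\ell^r\Z\cong Z$. So $\eta(z_a)=\zeta^a$ for a primitive
$\ell^r$-th root of unity $\zeta$. Take $\varpi=\ell$, and write
$N(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. If
$\vartheta^2=c_1\vartheta+c_2$, then
$$
g_n^{-1}z_ag_n=\begin{pmatrix}1+ac_1\ell^{n-r}&a\ell^{-r}\\
ac_2\ell^{2n-r}&1\end{pmatrix}\in N(a\ell^{-r})\,\GL_2(\Z_\ell).
$$
Thus the sums (\ref{short sum}) are those of Proposition \ref{sums} for
the function
$$
f_\zeta=\sum_{a\bmod\ell^r}\zeta^{-a}N(a\ell^{-r})f.
$$

We claim that $f_\zeta\notin\cA_0$. The diagonal matrices in
$\GL_2(\Z_\ell)$ fix $f$ and permute transitively the functions $f_\zeta$
with $\zeta$ primitive. If one of them lay in $\cA_0$, then all would. By
Fourier inversion on $\Z/\ell^r\Z$, the class of $f$ in $\cA/\cA_0$ would
then be fixed by $N(\ell^{-1})$, contrary to Lemma \ref{no invariants}.

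There are only finitely many pairs $(\eta|_\Delta,\zeta)$. So Proposition
\ref{sums} contradicts (\ref{short sum}) as soon as $n$ exceeds a bound
independent of $\eta$.
\end{proof}


\section{The $\Lambda$-adic height}


\subsection{The congruence}\label{congruence section}

Set
$$
\HH_n=\sum_{\gamma\in G_n}
\langle\gamma\kappa_n,\kappa_n\rangle_{K_n}\,\gamma^{-1}\in\Q_p[G_n].
$$
If $\chi$ has conductor $\fl^n$, then
\begin{equation}\label{interpolation}
\chi(\HH_n)=\frac{h(\chi)}{\#G_n}\cdot
\begin{cases}\alpha_\fl^{-2n}&\text{if }\fl\mid p,\\
1&\text{if }\fl\nmid p.\end{cases}
\end{equation}
When $\fl\mid p$, the trace compatibility of the $\kappa_n$ shows that the
$\HH_n$ form a projective system. This system is the $\Lambda$-adic height
$\HH$.

Places other than $v$ may also contribute denominators, and we remove them
as follows. Let $S$ be the set of primes of $K$ which divide $p\fn$, do
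not divide $\fl$, and are split over $F$. For $w\in S$ let
$\sigma_w\in G$ be the arithmetic Frobenius. For $w\mid\fl$ choose an
element $\gamma_w$ of infinite order in the inertia subgroup of $G$ at
$w$. Define
$$
e=\prod_{w\in S,\ w\mid p}(\sigma_w-\alpha_w)
\prod_{w\in S,\ w\mid\fn}(\sigma_w^2-1)
\prod_{w\mid\fl,\ w\mid p}(\gamma_w-1)\ \in\ \Z_p[[G]].
$$
By Lemma \ref{genus}, every factor has the form $\sigma-c$, where
$c\in\Z_p^\times$ and $\sigma\in G$ has infinite order.

\begin{Thm}\label{congruence}
The element $p^m\,ee^\iota\,\HH_n$ lies in $\Z_p[G_n]$, and
$$
p^m\,ee^\iota\,\HH_n\equiv
u\,ee^\iota\,\Theta_n(\lambda_0)\,\Theta_n(\lambda_1)\pmod p.
$$
\end{Thm}
\begin{proof}
Let $P=e\kappa_n$, so that
$ee^\iota\HH_n=\sum_\gamma\langle\gamma P,P\rangle_{K_n}\gamma^{-1}$. We
first check that $P$, and hence each of its conjugates, has trivial image
in $A_{w'}\otimes\Z_p$ for every place $w'\nmid v$ of $K_n$. Let $w$ be
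the prime of $K$ below $w'$.

If $w\nmid p\fn$, then $A_{w'}=0$. If $w\mid\fn^-$, then $w'$ is
unramified over $F$, and $A_{w'}$ has order prime to $p$ by (a). If
$w\mid\fn^+$, then $w'$ is again unramified. Since $p>3$, the group
$A_{w'}\otimes\Z_p$ is zero unless the reduction is multiplicative, and in
that case $\sigma_w$ acts on it by a sign. So it is killed by
$\sigma_w^2-1$.

There remain the primes $w\mid p$. If $w\in S$, then $\sigma_w$ acts on
$A_{w'}\otimes\Z_p$ by $\alpha_w$. If $w\mid\fl$, then $\gamma_w$ acts
trivially on it. Otherwise $w$ is inert over $F$ and splits completely in
$K_n$. It is not anomalous, by (b), and so $A_{w'}\otimes\Z_p=0$.

By Lemma \ref{integral}, only the places above $v$ contribute to
(\ref{sum}). These are permuted simply transitively by $G_n$. Hence
$$
\langle\gamma P,P\rangle_{K_n}\equiv\sum_{\sigma\in G_n}
b(\loc\,\sigma\gamma P,\loc\,\sigma P)\pmod{\Z_p}.
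$$
This proves the integrality claim. Multiply by $p^m\gamma^{-1}$, sum over
$\gamma$, and put $\sigma'=\sigma\gamma$. Since $m\ge1$, we find
$$
p^m\,ee^\iota\,\HH_n\equiv\sum_{\sigma,\sigma'\in G_n}
\beta(\loc\,\sigma'P,\loc\,\sigma P)\,\sigma'^{-1}\sigma\pmod p.
$$
We have
$\sum_\sigma\lambda_i(\loc\,\sigma P)\sigma^{-1}=e\,\Theta_n(\lambda_i)$.
By Corollary \ref{factorization}, the right hand side is therefore
$$
\tfrac12\,ee^\iota\big(\Theta_n(\lambda_0)\Theta_n(\lambda_1)^\iota
+\Theta_n(\lambda_1)\Theta_n(\lambda_0)^\iota\big).
$$
Lemma \ref{functional equation} completes the proof.
\end{proof}

When $\fl\mid p$, the theorem shows that
$p^m\,ee^\iota\,\HH\in\Z_p[[G]]$. A character $\chi_0$ of $\Delta$ induces
a homomorphism $\Z_p[[G]]\to\Z_p[\chi_0][[\Gamma]]$, which we denote by a
superscript, and we define
$$
\HH^{\chi_0}=
\frac{(p^m\,ee^\iota\,\HH)^{\chi_0}}{p^m\,(ee^\iota)^{\chi_0}}.
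$$
The first step of the next proof shows that the denominator is nonzero.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $\fl\mid p$, and let $\eta$ be the reduction of
$\chi_0$. In the integral domain $\bar\F_p[[\Gamma]]$, each factor of
$ee^\iota$ has image $c'\gamma-c$ with $c'\ne0$ and $1\ne\gamma\in\Gamma$.
So the image of $ee^\iota$ is nonzero. By Theorem \ref{theta}(1), the
images of $\Theta_\infty(\lambda_0)$ and $\Theta_\infty(\lambda_1)$ are
nonzero too. Theorem \ref{congruence} now shows that
$(p^m\,ee^\iota\,\HH)^{\chi_0}$ has nonzero reduction. This proves (1).

If moreover $F_\fl=\Q_p$, then $\Gamma\cong\Z_p$, and by Weierstrass
preparation a nonzero element of $\Z_p[\chi_0][[\Gamma]]$ vanishes at only
finitely many characters. There are finitely many $\chi_0$, so
(\ref{interpolation}) gives (2) in this case.

Suppose finally that $F_\fl=\Q_\ell$ with $\ell\ne p$. Let $\chi$ have
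conductor $\fl^n$, with $n$ large, and let $\eta$ be its reduction. Then
$\chi$ is injective on the cyclic $\ell$-group $\Gamma_n$, and hence so is
$\eta$. If $\sigma\in G$ has infinite order, the order of $\eta(\sigma)$
tends to infinity with $n$. Therefore $\eta(ee^\iota)\ne0$ for large $n$.
By Theorems \ref{theta}(2) and \ref{congruence},
$\chi(p^m\,ee^\iota\,\HH_n)$ is a $p$-adic unit, and so $h(\chi)\ne0$.
\end{proof}


\subsection{Elliptic curves over $\Q$}\label{applications}

\begin{Lem}\label{field}
Let $p>3$ be prime, and put $f=(p-1)/2$. There is a totally real field
$F$, of prime degree $r>p+1$ and with solvable Galois closure, in which
$p$ is unramified and has a prime factor of degree one and a prime factor
of degree $f$.
\end{Lem}
\begin{proof}
By the Grunwald--Wang theorem there is a totally real cyclic extension
$L_0/\Q$ of degree $f$ in which $p$ is inert. Choose a prime $r>p+1$ with
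$r\equiv1\pmod f$, and an injective character
$\theta:\Gal(L_0/\Q)\to\F_r^\times$. The group $H^1(\Q,\F_r(\theta))$ is
infinite and $H^1(\Q_p,\F_r(\theta))$ is finite. So there is a nonzero
global class which is trivial at $p$.

A cocycle representing this class defines an action of $\Gal(\bar\Q/\Q)$
on $\F_r$ by affine maps with linear part $\theta$. As the class is
nonzero, the image has order divisible by $r$, and the action is
transitive. Let $F$ be the corresponding field of degree $r$. Complex
conjugation acts by a translation of order at most two, hence trivially,
and so $F$ is totally real. A decomposition group at $p$ fixes a point.
Taking that point as origin, it acts through the unramified character
$\theta$ of order $f$, so its other orbits have length $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{potential}]
Let $F$ be as in Lemma \ref{field}. Let $\fl$ and $v$ be primes above $p$
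of degree $1$ and $f$. They are distinct because $f\ge2$. Given $E$ and
$K$, we verify the hypotheses of Theorem \ref{main}.

The curve $E$ is modular over $\Q$ by \cite{BCDT}. By cyclic base change
\cite{langlands} it is modular over the Galois closure of $F$, which is
solvable and totally real, and by cyclic descent it is modular over $F$.
We have $\fn^-=(1)$ and $[F:\Q]$ is odd, so the Heegner hypothesis holds.
The discriminant $\fd$ is prime to $p\fn$. It is nontrivial, since the
archimedean components of the quadratic character of $K/F$ have product
$(-1)^r=-1$ on the unit $-1$.

The prime $r$ does not divide $\#\GL_2(\F_p)$, so $F\cap\Q(E[p])=\Q$.
Hence $E[p]$ remains irreducible over $F$, and (a) holds. Finally
$\alpha_v^2=\alpha_p^{\,p-1}\equiv1\pmod p$, so $v$ is anomalous for $K$.
All other primes above $p$ split in $K$, and (b) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bsd}]
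Let $\chi$ be a character with $h(\chi)\ne0$; this excludes only finitely
many characters. Then $P_\chi$ and $P_{\chi^{-1}}$ are nonzero. For a
curve without complex multiplication, Nekov\'a\v r's theorem
\cite[Theorem 3.2]{nekovar} states that if $P_\chi\ne0$, then $P_\chi$
spans the $\chi$-component of $E(K_n)\otimes\bar\Q_p$. The $\chi$- and
$\chi^{-1}$-components are thus lines, and the height pairs them
perfectly. The components belonging to the excluded characters have total
dimension bounded independently of $n$. This proves the claims about the
rank and the kernel.

The twisted $p$-adic $L$-function vanishes at the central point, since the
Heegner hypothesis makes the sign of the functional equation $-1$.
Disegni's $p$-adic Gross--Zagier formula \cite[Theorem B]{disegni} states
that, for ordinary $E$ and non-exceptional $\chi$, the height $h(\chi)$ is
the product of the central derivative of this function and an explicit
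constant. No $\chi$ is exceptional, because $E$ has good reduction above
$p$. As $h(\chi)\ne0$, the derivative is nonzero.
\end{proof}


\end{document}
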